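# Dynamic edge orientation needs $2^{\log^* n}$ flips per update

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brodal and Fagerberg asked in 1999 whether a fully dynamic graph of bounded arboricity can be kept oriented with bounded out-degree using $O(1)$ amortized edge flips per update. We show that it cannot. For every constant out-degree, $\Omega(2^{\log^* n})$ flips per update are necessary. This holds even for forests of bounded degree, for fractional orientations, and when all updates are known in advance. We also prove a nearly matching upper bound of $2^{O(\log^* n\,\log\log^* n)}$, for every arboricity. For graphs of bounded degree the answer is $2^{\Theta(\log^* n)}$.

## 1. Introduction

The *density* of a graph $G$ is $\max_{S\ne\emptyset}|E(G[S])|/|S|$. It is at most the arboricity. A *fractional orientation* divides each edge into two nonnegative shares with sum 1, one at each end. The *load* of a vertex is the sum of its shares. When all shares are 0 or 1, this is an ordinary orientation and load is out-degree.

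Minimizing the maximum load is the LP dual of the densest subgraph problem [Ch]. The dynamic densest subgraph algorithms of Sawlani and Wang [SW], Chekuri et al. [C+], and Li and Quanrud [LQ] work by maintaining such orientations. We ask how much an orientation of low load must change as the graph changes.

An *update sequence* starts from the empty graph on $n\ge2$ vertices and inserts or deletes one edge at a time. A *schedule of load $\delta$* gives a fractional orientation with all loads at most $\delta$ after each update. Its *movement* is the total variation of the share at one fixed end of each edge, summed over all edges. The first orientation of a newly inserted edge is free. For ordinary orientations, movement is the number of flips.

Write $\mathrm{tow}(0)=1$, $\mathrm{tow}(k+1)=2^{\mathrm{tow}(k)}$, and $\log^*x=\min\{k:\mathrm{tow}(k)\ge x\}$. Logarithms are binary.

### Previous results

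The algorithm of Brodal and Fagerberg [BF], which we call BF, has a threshold $\Delta$. It orients each new edge arbitrarily. While some vertex has out-degree above $\Delta$, it reverses all out-edges of that vertex. For arboricity $\alpha$ and $\Delta=O(\alpha)$, they proved a bound of $O(\log n)$ amortized flips and asked whether $O(1)$ is possible.

Kowalik [Ko] obtained $O(1)$ flips with out-degree $O(\alpha\log n)$, and He, Tang and Zeh [HTZ] interpolated between these bounds. In November 2026, Hiken and Wein [HW] proved that BF with $\Delta=11\alpha$ makes $O(\alpha\log\log n)$ amortized flips. They note that no nontrivial lower bound was known. The preprint [P1] obtains $O(\log\log n)$ flips with out-degree $O(\alpha)$.

A further preprint [P2] announces "iterated logarithmic time". I could not consult its full text, so I cannot quote its exact bound. Nothing here depends on it, and Theorem 2 may overlap with it. Theorem 1 is consistent with a bound of $2^{O(\log^* n)}$, but it rules out a literal bound of $O(\log^* n)$.

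### New results

**Theorem 1 (main result).** Let $\alpha,\beta,N$ be positive integers with $\log^*N\ge\log^*\beta+6$. There is an update sequence on $\alpha N$ vertices, with arboricity at most $\alpha$ and maximum degree at most $4\beta\alpha$ at all times, on which every schedule of load $\beta\alpha$ has movement at least
$$2^{\log^*N-\log^*\beta-8}$$
per update. The sequence ends with the empty graph, so it can be repeated indefinitely.

Taking $\alpha=1$ answers the question of Brodal and Fagerberg negatively, already for forests. More generally, maintaining out-degree $\Delta$ on forests with $R\ge1$ amortized flips requires $\log^*\Delta\ge\log^*n-\log R-8$. The hard sequence is fixed in advance, so the bound applies to randomized and offline algorithms.

**Theorem 2.** Let $\alpha\ge1$ and $0<\varepsilon\le1$. Every update sequence whose density stays at most $\alpha$ has a schedule of load $(1+\varepsilon)\alpha$ with movement
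$$(2\log^*n/\varepsilon)^{O(\log^*n)}$$
per update. If the maximum degree stays at most $D$, movement $(2D/\varepsilon)^{O(\log^*n)}$ per update is also achievable. Both bounds also hold for the amortized number of flips of BF with any threshold $\Delta\ge(2+\varepsilon)\alpha$. All implied constants are absolute.

Thus, for fixed integers $\alpha\ge1$ and $\Delta>2\alpha$, the optimal amortized number of flips lies between $\Omega(2^{\log^*n})$ and $2^{O(\log^*n\log\log^*n)}$. If the maximum degree is bounded by a fixed $D\ge4\Delta$, it is $2^{\Theta(\log^*n)}$.

Section 2 proves Theorem 1, and Sections 3 and 4 prove Theorem 2. Section 5 gives consequences for densest subgraph and load balancing.

**Sources of ideas.** The lower bound iterates a version of the classical $\mathbb Z_2$-homology cover, used for example in [AGS]. Its first-difference argument is in the spirit of the Erdős–Hajnal stepping-up lemma. The upper bound takes three ideas from Hiken and Wein: nested vertex sets over a binary tree of time intervals, a telescoping count for these sets, and repair by augmenting paths. It also uses heavy paths [ST] and the tower-sized classes from the analysis of union–find [HU].

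## 2. The lower bound

**Definition.** A *sweep of width $r\ge1$* of a finite simple graph $H$ is a list of functions $t_0,\dots,t_r:V(H)\to\mathbb Z$ such that:

- **(S1)** $t_j(u)\le t_{j+1}(v)$ whenever $0\le j<r$ and $\operatorname{dist}(u,v)\le1$.
- **(S2)** For every integer $t$, the *bag* $B_t=\{v:t_0(v)\le t\le t_r(v)\}$ induces a forest.

Given functions satisfying (S1), let $G_t$ consist of the edges of $H[B_t]$. Pass from $G_t$ to $G_{t+1}$ by making first the deletions and then the insertions. Each edge is present during one nonempty interval of times, so this gives a sequence of $2|E(H)|$ updates that starts and ends empty. Every intermediate graph is a subgraph of some $G_t$.

**Lemma 3.** Every schedule of load $\delta$ for this sequence has movement at least $(r-1)(|E(H)|-\delta|V(H)|)$.

*Proof.* Let $x_t(e,v)$ be the share of $e$ at $v$ in the orientation of $G_t$. Fix $1\le j\le r-1$. By (S1), an edge $e=uv$ is present at times $t_j(u)$ and $t_j(v)$. Between these times its movement is at least
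$$x_{t_j(v)}(e,u)-x_{t_j(u)}(e,u)=1-x_{t_j(u)}(e,u)-x_{t_j(v)}(e,v).$$
Sum over all edges. The shares subtracted at a vertex $v$ are all taken at the single time $t_j(v)$, so they total at most $\delta$. The sum is therefore at least $|E(H)|-\delta|V(H)|$.

By (S1), $\max(t_j(u),t_j(v))\le\min(t_{j+1}(u),t_{j+1}(v))$. So different values of $j$ never count the same movement. ∎

We therefore need dense graphs with wide sweeps. The next lemma doubles the width at the price of one exponential in size. Informally, each new vertex gets a timestamp. It runs through the old sweep once as time approaches its timestamp, and once more in reverse as time moves away.

**Lemma 4 (doubling).** If a $D$-regular graph $H$ with $m$ edges has a sweep of width $r$, then some $D$-regular graph $H'$ with $m2^m$ edges has a sweep of width $2r$.

*Proof.* For $e=uv$, put $s(e)=\max(t_{r-1}(u),t_{r-1}(v))$. By (S1), each endpoint $w$ of $e$ satisfies
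$$t_0(w)\le t_{r-1}(w)\le s(e)\le t_r(w).\tag{1}$$
Number the edges $e_1,\dots,e_m$ so that $s(e_1)\le\dots\le s(e_m)$.

*The graph.* Let $V(H')=V(H)\times\{0,1\}^m$. For each $e_i=uv$ and each $x\in\{0,1\}^m$, join $(u,x)$ to $(v,x')$, where $x'$ is $x$ with bit $i$ flipped. Give this edge the *label* $i$. The vertex $(v,x)$ has exactly one edge above each edge at $v$. Hence $H'$ is $D$-regular, and non-backtracking walks in $H'$ project to non-backtracking walks in $H$.

*The sweep.* Put $\tau(v,x)=\sum_i x_i2^{m-i}$. For $0\le j\le r$, define
$$t'_{r-j}(p)=\min_{\operatorname{dist}(p,q)\le j}\tau(q),\qquad t'_{r+j}(p)=\max_{\operatorname{dist}(p,q)\le j}\tau(q).$$
If $\operatorname{dist}(p,q)\le1$, the ball of radius $j$ about either vertex lies in the ball of radius $j+1$ about the other. This gives (S1).

To prove (S2), suppose that a bag $B'_t$ contains a cycle $C$. Then $0\le t<2^m$. Let $z\in\{0,1\}^m$ be the binary expansion of $t$. Let $i$ be the least index such that some vertex $(v,x)$ of $C$ has $x_i\ne z_i$. It exists because adjacent vertices have different bit strings. Call the vertices of $C$ with $x_i\ne z_i$ *far*. All vertices of $C$ agree with $z$ before position $i$, so every edge of $C$ has label at least $i$.

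We claim that every far vertex $p=(v,x)$ has $v\in B_{s(e_i)}$.

First, $v$ is an endpoint of some $e_j$ with $j\ge i$. By (1), $t_r(v)\ge s(e_j)\ge s(e_i)$.

Second, a walk from $p$ that uses only labels greater than $i$ preserves the first $i$ bits. Along such a walk, $\tau$ stays strictly on one side of $t$. Since $p\in B'_t$, some walk of length at most $r$ from $p$ must therefore use a label $j\le i$. So $v$ is within distance $r-1$ of an endpoint $w$ of $e_j$. By (S1) and (1),
$$t_0(v)\le t_{r-1}(w)\le s(e_j)\le s(e_i).$$
This proves the claim.

Let $F=H[B_{s(e_i)}]$. It is a forest, and it contains $e_i$ by (1). If every vertex of $C$ is far, then $C$ projects to a closed non-backtracking walk in $F$.

Otherwise, take a maximal run of far vertices along $C$, together with the two edges of $C$ that bound it. Both bounding edges have label $i$. The projection is a non-backtracking walk in $F$ that uses $e_i$ twice.

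Both cases are impossible, because a non-backtracking walk in a forest is a path. ∎

The graph $H_0=K_{D,D}$ has a sweep of width 1. Give every left vertex $t_0=0$ and $t_1=D+1$, and give the $j$th right vertex $t_0=t_1=j$. Each bag then contains at most one right vertex.

Applying Lemma 4 $k$ times gives a $D$-regular graph $H_k$ with a sweep of width $2^k$. Its number of edges $m_k$ satisfies $2m_{k+1}=2m_k2^{m_k}\le2^{2m_k}$. Hence
$$|V(H_k)|\le 2m_k\le\mathrm{tow}\big(k+\log^*(2D^2)\big).\tag{2}$$

*Proof of Theorem 1.* Take $D=4\beta$ and $k=\log^*N-\log^*\beta-5\ge1$. Since $\log^*(32\beta^2)\le\log^*\beta+4$, inequality (2) gives $|V(H_k)|\le\mathrm{tow}(\log^*N-1)<N$.

Form $H$ by replacing each vertex of $H_k$ by $\alpha$ copies and each edge by $K_{\alpha,\alpha}$. The copies inherit the functions $t_j$, so (S1) holds. Each bag now induces a blown-up forest. Ordered by depth in that forest, each vertex has at most $\alpha$ earlier neighbors, so the arboricity is at most $\alpha$.

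The graph $H$ is $4\beta\alpha$-regular, so $|E(H)|-\beta\alpha|V(H)|=|E(H)|/2$. By Lemma 3, the movement per update is at least $(2^k-1)/4\ge2^{k-3}$. Add isolated vertices to reach $\alpha N$. ∎

## 3. The offline upper bound

We reverse the construction above, reducing a problem with $2^h$ time steps to one with $h$ time steps. To repeat the reduction when degrees are unbounded, we need a model in which groups of edge ends can move between vertices.

Throughout this section, fix $\alpha\ge1$ and $0<\varepsilon\le1$, and put $\rho=(1+\varepsilon)\alpha$.

### 3.1 Instances and a repair lemma

An *instance* of *horizon* $T$ has finite sets of vertices, *ports* and edges.

- Each port $p$ sits at a vertex $\pi_t(p)$ at each time $t\in\{1,\dots,T\}$.
- Each edge $e$ has a *lifetime* $J_e$, a nonempty interval of times. Each of its two ends is permanently attached to a port.
- The multigraph $G_t$ consists of the edges alive at time $t$, with their ends at the current positions of their ports. We require every $G_t$ to have density at most $\alpha$.

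A *move* is a pair $(p,t)$ with $\pi_t(p)\ne\pi_{t+1}(p)$. A *stay* of a port is a maximal time interval on which its position is constant. Schedules and movement are defined as before. Shares belong to edge ends, so a move of a port does not itself count as movement.

We use the fractional Hall theorem in the following form. Suppose each edge in a set has one or two *usable* ends. The edges can be fractionally assigned to usable ends with load at most $\delta$ if and only if

> **(H)** for every vertex set $X$, at most $\delta|X|$ edges have all their usable ends in $X$.

In particular, every $G_t$ has a fractional orientation of load $\alpha$.

**Lemma 5 (repair).** Assume (H). Let $x$ be a partial assignment to usable ends, with load at most $\delta$ and total unassigned mass $\phi$. For every $\eta>0$ there is a complete assignment $z$ to usable ends, with load at most $\delta+\eta$, such that $\sum_{\text{ends}}(x-z)^+\le\delta\phi/\eta$.

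*Proof.* Write $\ell(v)$ for the load of $v$ under $z$, and call $v$ *full* if $\ell(v)\ge\delta+\eta$. Consider the complete assignments $z$ such that

1. $\sum_v(\ell(v)-\delta)^+\le\phi$, and
2. $z\ge x$ on every end whose vertex is not full.

They form a compact set, which contains every completion of $x$. Choose one that minimizes $\sum_v(\ell(v)-\delta-\eta)^+$.

Suppose that $\ell(v)>\delta+\eta$ for some $v$. Draw an arc $u\to u'$ whenever some edge has a positive share at $u$ and a usable end at $u'$. Let $X$ be the set reachable from $v$. Every edge with a positive share in $X$ has all its usable ends in $X$. By (H), some vertex of $X$ is not full.

Shift a small amount of mass along a shortest path from $v$ to a vertex that is not full. Shares decrease only at full vertices, and full vertices remain full. Conditions 1 and 2 are preserved and the objective decreases, a contradiction.

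So all loads are at most $\delta+\eta$. By condition 1, at most $\phi/\eta$ vertices are full. Condition 2 now gives the stated bound. ∎

### 3.2 From times to scales

Let $T=2^h$ with $h\ge1$. The dyadic subintervals of $\{1,\dots,T\}$ form a binary tree, in which an interval of length $2^j$ has *height* $j$. A *vertical path* in a rooted forest runs from a node up to one of its ancestors, possibly itself. Write $\partial_LQ$ and $\partial_RQ$ for the first and last times of an interval $Q$.

A *chain* consists of an edge $e$, a side $\sigma\in\{L,R\}$, and a vertical path of non-root dyadic intervals $Q$, all with $\partial_\sigma Q\in J_e$. A *chain system* is a set of chains in which distinct chains with the same edge and side have disjoint paths.

Let $K_{Q,\sigma}$ be the subgraph of $G_{\partial_\sigma Q}$ formed by the edges that have a chain of side $\sigma$ through $Q$. A *chain schedule of load $\delta$* gives each $K_{Q,\sigma}$ a fractional orientation $x_{Q,\sigma}$ of load at most $\delta$. Its movement is the total variation of the shares along the chains.

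**Lemma 6.** Consider an instance of horizon $2^h$ with $m$ edges and $M$ moves, and let $\mu\ge m+\alpha M$. It has a system of at most $20\mu/\varepsilon$ chains with the following property. For $\rho\le\delta\le3\alpha$ and $0<\eta\le\alpha$, every chain schedule of load $\delta$ and movement $W$ yields a schedule of load $\delta+\eta$ and movement
$$W+O\!\left(\frac{\alpha\mu}{\varepsilon\eta}\right).$$

*Proof.*

**Step 1: nested sets.** Start with empty sets $Z_t$. For each move $(p,t)$, put both $\pi_t(p)$ and $\pi_{t+1}(p)$ into both $Z_t$ and $Z_{t+1}$. Then $\sum_t|Z_t|\le4M$.

We define vertex sets $S_I\supseteq S_I^0$ from the leaves upward. For a leaf $I=\{t\}$, let $S_I^0=Z_t$. Otherwise, let $S_I^0$ be the union of the sets $S_{I'}$ over the two children $I'$ of $I$.

Let $I^+$ be $I$ extended by one time step on each side, within the horizon. If a port moves within $I^+$, then all its positions during $I^+$ lie in $S_I^0$. So for every $S\supseteq S_I^0$:

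> **(∗)** Throughout $I^+$, each port either remains in $S$ or remains at a single vertex outside $S$.

For such $S$, let $E_I(S)$ be the set of edges whose lifetime meets $I$ and whose two ports lie in $S$ during $I$. Choose $S_I\supseteq S_I^0$ to maximize $|E_I(S)|-\rho|S|$, and put $A_I=E_I(S_I)$. If $P$ is the parent of $I$, then $S_I\subseteq S_P$ and $A_I\subseteq E_P(S_P^0)\subseteq A_P$.

**Step 2: counting.** Let $a_I=|S_I\setminus S_I^0|$. Let $b_I$ count the edges of $A_I$ that lie in $A_{I'}$ for no child $I'$ of $I$. Comparing $S_I$ with $S_I^0$ gives $b_I\ge\rho a_I$. Put
$$a=\sum_Ia_I,\qquad b=\sum_Ib_I,\qquad o_V=\sum|S_I\cap S_{I'}|,\qquad o_E=\sum|A_I\cap A_{I'}|,$$
where the last two sums run over unordered pairs of siblings. Telescoping over the tree gives
$$0\le|S_{\rm root}|=\sum_t|Z_t|+a-o_V,\qquad m\ge|A_{\rm root}|=b-o_E.$$

An edge in $A_I\cap A_{I'}$ is alive at the last time of the left sibling. By (∗), both its ends then lie in $S_I\cap S_{I'}$. The density bound gives $o_E\le\alpha o_V$. Therefore
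$$\rho a\le b\le m+\alpha o_V\le m+\alpha a+4\alpha M.$$
It follows that $\alpha a\le4\mu/\varepsilon$, and hence
$$\alpha o_V\le8\mu/\varepsilon,\qquad b\le9\mu/\varepsilon.\tag{3}$$

**Step 3: the chains.** Fix an edge $e$. Call $t\in J_e$ a *core time* of $e$ if $e\in A_{\{t\}}$. Every other $t\in J_e$ lies in a largest dyadic interval $I$ with $e\notin A_I$, which we call a *cell* of $e$. The core times and the cells, intersected with $J_e$, partition $J_e$.

A cell is *exceptional* if it contains an endpoint of $J_e$, and *ordinary* otherwise. Each edge has at most two exceptional cells. An ordinary cell $I$ is not the root and satisfies $I^+\subseteq J_e$. Its *side* is $L$ or $R$ according as it is a left or right child. A *run* is a maximal sequence of ordinary cells of $e$ that are adjacent in time and have the same side.

If a left cell is immediately followed by a right cell, the two are siblings. In that case $e$ is counted in $b_P$ for their parent $P$. Each core time $t$ is counted in $b_{\{t\}}$. An edge with $i$ core times has at most $i+1$ maximal stretches of adjacent ordinary cells, and a stretch with $j$ left-to-right changes has at most $2j+2$ runs. So there are at most $2m+2b\le20\mu/\varepsilon$ runs in all.

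Consider a run $I_1,\dots,I_s$ of right cells, in time order, and let $I_i'$ be the sibling of $I_i$. The intervals $I_i$ and $I'_{i+1}$ end at the same time. The first is a right child and the second a left child, so $I_i\subsetneq I'_{i+1}$. Hence $I_1'\subsetneq\dots\subsetneq I_s'$.

Assign to this run the chain with edge $e$, side $R$, and the path from $I_1'$ to $I_s'$. For each $Q$ on the path, the time $\partial_RQ+1$ lies in the run. Thus $\partial_RQ\in J_e$, and different right runs of $e$ give disjoint paths. Treat left runs symmetrically. This defines the chain system.

**Step 4: one orientation for each cell.** Let a chain schedule be given. For a dyadic interval $I$, let $F_I$ be the set of edges that have $I$ as a cell. Put $\Lambda_I=S_P\setminus S_I$ if $I$ has parent $P$. For the root, let $\Lambda_I$ be the complement of $S_I$.

Call an end of an edge in $F_I$ usable if its port lies outside $S_I$ during $I$. Every edge of $F_I$ has a usable end. By (∗), a usable end remains at one vertex of $\Lambda_I$ throughout $I^+$. For $X\subseteq\Lambda_I$, the choice of $S_I$ gives
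$$|E_I(S_I\cup X)|-|A_I|\le\rho|X|\le\delta|X|.$$
So $F_I$ satisfies (H).

Define a partial assignment of $F_I$ as follows. If $I$ is exceptional for $e$, leave $e$ unassigned. Otherwise, let $\sigma$ be the side of $I$ and $I'$ its sibling, and keep the shares that $x_{I',\sigma}$ puts on the usable ends of $e$. Since $\partial_\sigma I'\in I^+$, this assignment has load at most $\delta$. Let $\phi_I$ be its unassigned mass.

Consider the mass discarded from edges for which $I$ is ordinary. Those outside $A_{I'}$ are counted in $b_P$, so they contribute at most $b_P$. For an edge in $A_{I'}$, an unusable end lies in $S_I\cap S_{I'}$ at time $\partial_\sigma I'$, by (∗). These edges contribute at most $\delta|S_I\cap S_{I'}|$. By (3),
$$\sum_I\phi_I\le2m+2b+2\delta o_V=O(\mu/\varepsilon).$$

Lemma 5 gives a complete assignment $z_I$ of $F_I$, supported on $\Lambda_I$, with load at most $\delta+\eta$. On the edges for which $I$ is ordinary, passing from $x_{I',\sigma}$ to $z_I$ takes movement at most $(1+\delta/\eta)\phi_I$.

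**Step 5: the schedule.** During its cell $I$, orient $e$ by $z_I$. At time $t$, give $A_{\{t\}}$ any fractional orientation of load $\alpha$; it is supported on $S_{\{t\}}$. The set $S_{\{t\}}$ and the sets $\Lambda_I$ with $t\in I$ are pairwise disjoint. So all loads are at most $\delta+\eta$.

An edge changes orientation only between consecutive cells or core times. The number of such transitions that are not inside a run is at most the total number of runs, exceptional cells and core times. This is $O(\mu/\varepsilon)$, and each costs at most 1. By the triangle inequality, the transitions inside runs cost at most
$$W+2(1+\delta/\eta)\sum_I\phi_I.$$
This proves the lemma. ∎

### 3.3 From scales back to times

We now turn a chain system into an instance of horizon $h$, in which the heights $0,\dots,h-1$ serve as times.

A *site* is a triple $(v,Q,\sigma)$, where $v$ is a vertex, $Q$ is a non-root dyadic interval, and $\sigma$ is a side. Its parent is $(v,P,\sigma)$, where $P$ is the parent of $Q$, provided $P$ is not the root. The sites thus form a forest.

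Each chain has two *strands*, one for each end of its edge. The strand of an end with port $p$ is the sequence of sites $(\pi_{\partial_\sigma Q}(p),Q,\sigma)$, as $Q$ runs along the chain.

The new vertices will be disjoint vertical paths of sites, apart from some private vertices introduced below. A sequence of sites at consecutive heights, all covered by these paths, defines a new port. At each height it sits at the new vertex containing its current site, and it is stationary before its first site and after its last. We will cut the strands into pieces that each follow one new port.

We use the standard heavy-path decomposition. In a rooted forest with at most $N$ leaves, join each node to a child with the most leaves below it. Every vertical path meets at most $1+\log N$ of the resulting paths.

The difficulty is to keep the number of moves small through repeated reductions. Fix the total number $k\ge1$ of reductions, and put $c=(k+2)^2$.

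Call an instance *organized* if some of its ports, including all that move, are grouped into *districts* as follows. Different districts visit disjoint sets of vertices. Each district has a *rank* $\lambda\ge c^2$, a *base* $N\le2^\lambda$, and an *age* $g\in\{0,\dots,k\}$, such that

- each of its ports has at most $\lambda^{2g+2}$ stays, and
- its ports make at most $N\lambda^{(g+2)^2}$ moves in total.

The *budget* of an organized instance is the sum of $N\lambda^c$ over its districts. It bounds the number of moves and does not depend on the ages.

**Lemma 7.** Take an organized instance of horizon $2^h\le\mathrm{tow}(k)$, with budget $\mathcal B$ and all ages below $k$. For any system of $C$ chains, there is an organized instance of horizon $h$ such that:

1. It has $m'=O(k^3C)$ edges and budget at most $\mathcal B+2kC/\alpha$.
2. Each of its districts has age 0, or age one more than an old district.
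3. Any schedule for it of load $\delta\ge\alpha$ and movement $W$ gives a chain schedule of load $\delta$ and movement at most $W+m'$.

*Proof.*

**Step 1: stems and tracks.** For each move $(p,\theta)$ and each side $\sigma$, define a *track*: the sequence of sites $(\pi_{\partial_\sigma Q}(p),Q,\sigma)$ over all non-root dyadic intervals $Q\ni\theta$. As $Q$ grows, $\partial_\sigma Q$ is monotone. So if $p$ has at most $d$ stays, the track consists of at most $d$ vertical paths.

Consider a strand with port $p$. Its *stem* is the initial part, possibly empty, in which $p$ is stationary throughout $Q$. The stem is a vertical path of sites. The next interval of the strand, if there is one, contains a time $\theta$ such that $(p,\theta)$ is a move. The rest of the strand follows the corresponding track.

**Step 2: old districts.** Discard districts that have no moves. Consider a district with parameters $\lambda,N,g$ and $M_0\ge1$ moves, and put $d=\lambda^{2g+2}$. Its $2M_0$ tracks consist of at most $2M_0d$ vertical paths. Mark the bottom site of each such path. The marked sites and their ancestors form the *skeleton* of the district. Different districts have their skeletons in different trees.

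Since $\lambda\ge c^2\ge81$, both $c$ and $\log\lambda$ are at most $\sqrt\lambda$. Hence
$$\log(2M_0d)\le1+\lambda+(c+2k+2)\log\lambda\le\lambda+2c\log\lambda\le3\lambda.$$
Make each heavy path of the skeleton a new vertex. A vertical path in the skeleton then meets at most $4\lambda$ new vertices.

Create one port for each track, and one port for the path from each marked site to the root of its tree. Each of these ports has at most $4\lambda d\le\lambda^{2g+4}$ stays. Their total number of moves is at most
$$2M_0\cdot4\lambda d+2M_0d\cdot4\lambda\le\lambda^{2g+4}M_0\le N\lambda^{(g+3)^2}.$$
They therefore form a district with the same rank and base, and with age $g+1$.

The part of any stem that lies in the skeleton follows one of the root paths. So each strand needs at most two pieces inside skeletons: one on a root path and one on a track.

**Step 3: the remaining sites.** Only stems visit sites outside the skeletons. The *weight* of such a site is the number of stems that start in its subtree, divided by $\alpha$. Weights are nondecreasing upward.

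Set $\lambda_1=c^2$ and $\lambda_{i+1}=2^{\lambda_i/c}$. Set $w_0=1$ and $w_i=\lambda_i^c$ for $i\ge1$, so that $w_{i+1}=2^{\lambda_i}$ for $i\ge1$. The numbers $y_i=\lambda_i/c^2$ satisfy $y_1=1$ and $y_{i+1}=2^{cy_i}/c^2\ge2^{y_i}$. Hence the $w_i$ are increasing, and $2^{\lambda_k}\ge\mathrm{tow}(k)$.

For $0\le i<k$, let *class* $i$ consist of the sites outside the skeletons with weight in $[w_i,w_{i+1})$. Class $k$ consists of those with weight at least $w_k$. A stem meets each class in a single vertical path, if at all.

Suppose a connected component of class $i$ has $N$ leaves. These leaves have disjoint subtrees, so
$$Nw_i\le\text{the weight of the top site of the component}.\tag{4}$$
We distinguish three cases.

- *Weight below 1.* Give this part of each stem its own private vertex and stationary port.
- *Class 0.* Make each heavy path of each component a new vertex with one stationary port. By (4), a component has at most $w_1$ leaves. So a stem needs at most $1+\log w_1=1+2c\log c$ pieces here.
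- *Class $i\ge1$.* Make each heavy path of each component a new vertex. Create a port for each of the component's $N$ leaf-to-top paths. A stem needs one piece here.

In the last case $N\le2^{\lambda_i}$. For $i<k$ this follows from (4), and for $i=k$ from $N\le2^h$. Each of the $N$ ports has at most $1+\lambda_i\le\lambda_i^2$ stays. So these ports form a district of rank $\lambda_i$, base $N$ and age 0, whose budget is $Nw_i$.

Within one class, the top sites of different components have disjoint subtrees. By (4), their budgets total at most $2C/\alpha$. Summing over the $k$ classes gives the claimed budget.

**Step 4: the new edges.** Each strand has been cut into at most $k+4+2c\log c=O(k^3)$ pieces. Cut each chain wherever either of its strands is cut. Each resulting piece is a new edge. Its lifetime is its range of heights, and its ends are attached to the ports chosen above.

Distinct sites of the same height never share a new vertex. So the new graph at height $j$ is the disjoint union of the graphs $K_{Q,\sigma}$ with $Q$ of height $j$, except that sites of weight below 1 are split into private vertices. Splitting vertices does not increase density, so this is a valid instance.

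Finally, read a schedule for the new instance as a chain schedule. A site of weight below 1 carries fewer than $\alpha\le\delta$ ends, so its load constraint holds automatically. Every other load constraint is one of the new instance. Each cut adds at most 1 to the movement. ∎

**Bounded degree.** Suppose there are no moves and every $G_t$ has maximum degree at most $D$. Then Lemma 7 holds with $m'\le(1+2D)C$, with no moves in the new instance and with the same degree bound.

Indeed, every strand is now a vertical path. The strands and their ancestors form a forest with at most $2C$ leaves, so at most $2C$ of its sites have two children. Disconnect each such site from its children. Make each resulting path a vertex with one stationary port. Each disconnected site cuts at most $D$ strands, which gives the bound on $m'$.

### 3.4 Iterating the reduction

Take an instance with $m$ edges, no moves, and horizon $\mathrm{tow}(k)$. Apply Lemmas 6 and 7 in turn, $k$ times. Let $\mu_i$ be the number of edges plus $\alpha$ times the budget after $i$ reductions. Then
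$$\mu_0=m,\qquad\mu_{i+1}=O(k^3/\varepsilon)\,\mu_i.$$

The last instance has horizon 1, so it has a schedule of load $\rho$ and movement 0. Lift this schedule back through the reductions, with $\eta=\varepsilon\alpha/k$ each time. The final load is $(1+2\varepsilon)\alpha\le3\alpha$, and the movement is
$$O(k/\varepsilon^2)\sum_{i=0}^k\mu_i\le m\,(2k/\varepsilon)^{O(k)}.$$
For maximum degree $D$, we instead have $\mu_{i+1}=O(D/\varepsilon)\mu_i$, which gives movement $m(2D/\varepsilon)^{O(k)}$.

Now split an update sequence into phases of $n^2$ updates, the last possibly shorter. Regard each phase as an instance with one stationary port per vertex, treating a reinserted edge as a new edge. Pad its horizon to $\mathrm{tow}(k)$, where $k=\log^*n+1$.

The number of edges carried into a phase is at most the length of the previous phase. So the total number of edges in all instances, and the total movement between phases, are linear in the number of updates. Replacing $\varepsilon$ by $\varepsilon/2$ proves the offline statements of Theorem 2.

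## 4. The online algorithm

The potential argument of [BF] also works against fractional schedules and with varying thresholds.

**Lemma 8.** Let $0<\gamma<1$. Suppose a sequence of $m$ updates has a schedule of movement $W$ whose loads after update $t$ are at most $\delta_t$. If BF uses a threshold of at least $2\delta_t/(1-\gamma)$ after update $t$, it makes at most $(m+W)/\gamma$ flips.

*Proof.* Let $\Phi$ be the sum, over the edges $u\to v$ of BF's orientation, of the schedule's share of that edge at $v$. Initially $\Phi=0$, and always $\Phi\ge0$. Updates and changes in the schedule increase $\Phi$ by at most $m+W$ in total.

Suppose BF reverses the $d$ out-edges of $u$, and let $s\le\delta_t$ be their total share at $u$. Their contribution to $\Phi$ changes from $d-s$ to $s$. This is a decrease of at least $d-2\delta_t\ge\gamma d$. ∎

Take the offline schedule of load $(1+\varepsilon/4)\alpha$, and $\gamma=\varepsilon/6$. Since $2+\varepsilon/2\le(1-\varepsilon/6)(2+\varepsilon)$, Lemma 8 applies to every threshold $\Delta\ge(2+\varepsilon)\alpha$. This completes the proof of Theorem 2. ∎

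BF takes constant time per update and per flip, provided each deletion comes with a pointer to its edge. So the same bounds hold for its amortized update time.

## 5. Two consequences

### Certificates for densest subgraph

A fractional orientation of load $\delta$ certifies that the density is at most $\delta$. By Theorem 1, no constant-factor certificate of this kind can be maintained with constant movement per update. For a $(1+\varepsilon)$-certificate, the lower bound gains a factor $1/\varepsilon$.

**Corollary 9.** Let $0<\varepsilon\le1$ and $\log^*(\varepsilon n)\ge6$. On some dynamic $n$-vertex forest, every schedule of load $1+\varepsilon$ has movement $\Omega(\varepsilon^{-1}2^{\log^*(\varepsilon n)})$ per update.

*Proof.* Take $H=H_k=(V,E)$ with $D=8$ and $k=\log^*(\varepsilon n)-5$. Its sweep has width $r=2^k$, and $|E|\le\varepsilon n$ by (2). Put $\ell=\lceil1/(4\varepsilon)\rceil\le1/\varepsilon$.

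Replace each edge $uv$ by a path $f_1,\dots,f_\ell$ from $u$ to $v$. This uses at most $\ell|E|\le n$ vertices. Insert $f_2,\dots,f_\ell$ permanently, and let $f_1$ be present exactly when $uv$ is present in the sequence of Lemma 3. The graph is always a forest.

Let $a_i$ be the share of $f_i$ at its end nearer to $u$. The load constraints at internal vertices give $a_{i+1}\le a_i+\varepsilon$. Fix $1\le j\le r-1$. Let $s_u$ be the path's share at $u$ at time $t_j(u)$, and let $s_v$ be its share at $v$ at time $t_j(v)$. Between these two times, each $a_i$ changes by at least
$$1-s_u-s_v-(\ell-1)\varepsilon\ge\tfrac34-s_u-s_v.$$
Summing as in Lemma 3, the movement is at least
$$(r-1)\,\ell\left(\tfrac34|E|-2|V|\right)=(r-1)\,\ell\,|E|/4.$$
Repeat the sequence $\ell$ times. There are at most $3\ell|E|$ updates, including the permanent insertions. So the movement per update is at least $(r-1)\ell/12$. ∎

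These bounds concern algorithms that maintain the orientation explicitly. They do not apply to algorithms that only report the density or a dense subgraph.

### Load balancing with departures

Regard vertices as machines and edges as unit jobs with two admissible machines. When jobs only arrive, Gupta, Kumar and Stein [GKS] achieve a constant competitive ratio with $O(1)$ amortized reassignments. With departures this is impossible.

**Corollary 10.** Suppose such jobs arrive and depart on $n$ machines, with at most one job present for each pair of machines. Keeping the makespan within any constant factor of the current optimum requires $\Omega(2^{\log^*n})$ amortized reassignments. A deterministic polynomial-time online algorithm achieves a constant factor with $2^{O(\log^*n\log\log^*n)}$ amortized reassignments.

*Proof.* A nonempty forest has optimum makespan 1, so Theorem 1 gives the lower bound.

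For the upper bound, let $\alpha_t$ be the larger of 1 and the optimum makespan at time $t$. It bounds the density and can be computed by maximum flow. Give each job the least class $i\ge0$ such that $\alpha_t\le2^i$ at some time in its lifetime.

Every class-$i$ job alive at time $t$ is also alive at the nearest time before or after $t$, inclusive, at which the optimum is at most $2^i$. So class $i$ always has density at most $2^{i+1}$. By Theorem 2 it has a schedule of load $2^{i+2}$.

Only classes with $2^i<2\alpha_t$ are present at time $t$. The union of their schedules therefore has load at most $16\alpha_t$. Now apply Lemma 8 with thresholds $48\alpha_t$ and $\gamma=1/3$. ∎

Two questions remain open: the exact base of the exponential, and whether the factor $\log\log^*n$ in the exponent is needed when degrees are unbounded.
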